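\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\define}[1]{\textsf{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
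\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Rational torsion on quaternionic abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the groups $A(\Q)_{\tors}$, where $A/\Q$ is an abelian surface whose geometric endomorphism algebra contains a Galois-stable indefinite quaternion division algebra. There are exactly fifteen. This extends a theorem of Laga and Shnidman on Pryms of bielliptic Picard curves to all discriminants, orders and polarizations. For geometrically simple $A$ we obtain the sharp bound $|A(\Q)_{\tors}|\leq 18$, with no maximality assumption on the endomorphism ring. For maximal orders, Laga, Schembri, Shnidman and Voight left seven groups undecided. We show that three of them occur infinitely often and that three never occur. The last occurs at most finitely often for each discriminant, and never for discriminant $6$.
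\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \define{quaternionic surface} is an abelian surface $A/\Q$ together with a $\Gal_{\Q}$-stable subalgebra
\[
B\subset \End^0(A_{\Qbar})
\]
which is an indefinite quaternion division algebra over $\Q$. Either $A$ is geometrically simple and $B=\End^0(A_{\Qbar})$, or $A_{\Qbar}$ is isogenous to the square of a CM elliptic curve. Nothing is assumed about the order $B\cap\End(A_{\Qbar})$, so the notion is invariant under isogeny.

Laga and Shnidman \cite{LS} showed that the Prym variety of a bielliptic Picard curve $y^3=x^4+ax^2+b$ over $\Q$, simple or not, is a quaternionic surface of discriminant $6$. Their main theorem \cite[Theorem 1.1]{LS} is that the rational torsion subgroups of these Pryms are exactly
\begin{equation}\label{eq:LS}
\{0\},\ \Z/2\Z,\ \Z/3\Z,\ \Z/6\Z,\ (\Z/2\Z)^2,\ (\Z/3\Z)^2,\ \Z/3\Z\times\Z/6\Z,
\end{equation}
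each for infinitely many $\Qbar$-isomorphism classes. Here we carry out the classification for all quaternionic surfaces.

\subsection{Rational torsion subgroups}

\begin{theorem}\label{thm:main}
The torsion subgroup $A(\Q)_{\tors}$ of a quaternionic surface $A$ is isomorphic to one of the following fifteen groups:
\begin{enumerate}
\item $\Z/n\Z$ with $n\in\{1,2,3,4,6\}$, or $\Z/2\Z\times\Z/2n\Z$ with $n\in\{1,2,3\}$, or $\Z/3\Z\times\Z/3n\Z$ with $n\in\{1,2\}$;
\item $(\Z/2\Z)^3$;
\item $(\Z/2\Z)^4$, $(\Z/2\Z)^2\times\Z/4\Z$ or $(\Z/4\Z)^2$;
\item $(\Z/6\Z)^2$.
\end{enumerate}
All fifteen groups occur.
\end{theorem}

\begin{theorem}\label{thm:simple}
If $A$ is a geometrically simple quaternionic surface, then $A(\Q)_{\tors}\not\simeq(\Z/6\Z)^2$, and hence $|A(\Q)_{\tors}|\leq 18$. Each of the eleven groups in $(1)$ and $(2)$ is the torsion subgroup of infinitely many geometrically simple quaternionic surfaces, pairwise non-isomorphic over $\Qbar$. For the ten groups in $(1)$ one can take $\End(A_{\Qbar})$ to be a maximal order of discriminant $6$.
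\end{theorem}

When the geometric endomorphism ring is maximal, more groups can be ruled out.

\begin{theorem}\label{thm:maximal}
Let $A/\Q$ be an abelian surface such that $\End(A_{\Qbar})$ is a maximal order in a quaternion division algebra of discriminant $D$. Then $A(\Q)_{\tors}$ is one of the ten groups in Theorem~$\ref{thm:main}(1)$, or $(\Z/2\Z)^3$. The group $(\Z/2\Z)^3$ does not occur if $D=6$, if $D$ is odd, or if $D$ has a prime factor $\equiv1\pmod 4$. For each other $D$, it occurs for at most finitely many $\Qbar$-isomorphism classes.
\end{theorem}

In particular, for the maximal order of discriminant $6$, which is the order acting on the Pryms of \cite{LS}, exactly ten groups occur. They are the groups \eqref{eq:LS} together with
\begin{equation}\label{eq:new}
\Z/4\Z,\qquad \Z/2\Z\times\Z/4\Z,\qquad \Z/2\Z\times\Z/6\Z.
\end{equation}

\subsection{Methods}
The Galois group acts on $B$ by conjugation, and the sign of the reduced norm of the conjugating element cuts out an imaginary quadratic field $K$. Our main observation is that if $p$ ramifies in $K$, then the prime-to-$p$ rational torsion embeds in $(\Z/2\Z)^2$ (Proposition~\ref{prop:ramified}). Any other torsion therefore nearly determines $K$. We then know which small primes are inert in $K$, and at these primes the characteristic polynomial of Frobenius has very few possible values. No machine computation is needed.

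The groups \eqref{eq:new} come from three quotients of Shimura curves with level structure, which we show are isomorphic to $\PP^1_{\Q}$. The restriction on $D$ in Theorem~\ref{thm:maximal} comes from Hilbert reciprocity, and the case $D=6$ reduces to the classical equation $y^2=x^4-x^2+1$.

\subsection{Previous results}
Apart from \cite{LS}, the closest work is that of Laga, Schembri, Shnidman and Voight \cite{LSSV}. Under the hypothesis of Theorem~\ref{thm:maximal}, they prove that $|A(\Q)_{\tors}|\leq18$, and more precisely that $A(\Q)_{\tors}$ appears in \eqref{eq:LS}, in \eqref{eq:new}, or among
\[
\Z/12\Z,\qquad (\Z/2\Z)^2\times\Z/4\Z,\qquad (\Z/4\Z)^2,\qquad (\Z/2\Z)^3.
\]
They ask whether any of the seven groups outside \eqref{eq:LS} occurs, and suggest studying Shimura curves with level structure to find out. They also ask whether maximality can be dropped, and point to a Jacobian with non-maximal endomorphism ring and torsion of order $12$. For arbitrary orders, the bound $|A(\Q)_{\tors}|\leq72$ follows from work of Clark and Xarles \cite{CX}.

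The Galois action on $B$ and the shape of Frobenius polynomials at good primes were studied by Dieulefait and Rotger \cite{DR,DR2}. The factorization of the Galois action in \S\ref{subsec:tate} is a form of the enhanced Galois representation of \cite[\S3.5]{LSSV} and of the tensor decomposition of Fit\'e and Guitart \cite{FG}. For surfaces of $\GL_2$-type, related local arguments appear in \cite{Rotger} and \cite[\S\S4--5]{LSSV}. Our use of the Lie algebra in \S\ref{subsec:222} is modelled on the splitting conditions of \cite{Jordan} and \cite{BFGR}.

\subsection{Future work}
Two questions about geometrically simple surfaces remain open. We do not know whether a group of order $16$ occurs for such a surface; its geometric endomorphism ring would have to be non-maximal. Nor do we know whether the finitely many exceptions allowed for each $D$ by the last sentence of Theorem~\ref{thm:maximal} exist.

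\subsection{Structure of paper}
Section~\ref{sec:galois} describes the action of inertia and Frobenius on the Tate module. The examples are constructed in \S\ref{sec:families}. Theorems~\ref{thm:main} and~\ref{thm:simple} are proved in \S\ref{sec:classify}, and Theorem~\ref{thm:maximal} in \S\ref{sec:maximal}.

\subsection{Notation and conventions}
\begin{itemize}
\item The discriminant of $B$ is $D$; it has at least two prime factors. We write $\bar\beta$, $\trd(\beta)$ and $\nrd(\beta)$ for the conjugate, reduced trace and reduced norm of a quaternion $\beta$, and $B_\ell=B\otimes\Q_\ell$.
\item The quaternion algebra over $\Q$ with anticommuting generators of squares $x$ and $y$ is $(x,y)$, and $(x,y)_\ell$ is the Hilbert symbol.
\item The Tate modules of $A$ are $T_\ell\subset V_\ell$, and $\varepsilon_\ell$ is the $\ell$-adic cyclotomic character. Galois groups act on the left.
\item For each prime $p$ we fix a decomposition group, with inertia subgroup $I_p$. A \define{Frobenius element} at $p$ is any element of the decomposition group inducing $x\mapsto x^p$ on $\overline{\F}_p$, whether or not $A$ has good reduction at $p$.
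\item Throughout, $N=A(\Q)_{\tors}$.
\end{itemize}

\section{Quaternionic surfaces and their Galois representations}\label{sec:galois}

Let $A$ be a quaternionic surface.

\subsection{Galois action on the endomorphisms}
Let $G=\Gal(L/\Q)$ be the finite quotient of $\Gal_\Q$ which acts faithfully on $B$. By the Skolem--Noether theorem, for each $\sigma\in\Gal_\Q$ there is $a_\sigma\in B^\times$ with
\[
\sigma\beta\sigma^{-1}=a_\sigma^{-1}\beta a_\sigma\qquad(\beta\in B).
\]
We scale $a_\sigma$ so that its reduced norm is a squarefree integer. This determines it up to a sign, which we choose as convenient. Write
\[
\nrd(a_\sigma)=\chi(\sigma)m_\sigma,\qquad \chi(\sigma)=\pm1,\quad m_\sigma\geq1.
\]
Then $\chi$ is a character of $G$. We call $\sigma$ a \define{reflection} if $\chi(\sigma)=-1$.

\begin{lemma}\label{lem:mu}
There is $\mu\in B$ such that $\mu^2=-t$ for a squarefree integer $t\geq1$, and $\sigma\mu\sigma^{-1}=\chi(\sigma)\mu$ for all $\sigma$. Moreover:
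\begin{enumerate}
\item If $\chi(\sigma)=-1$, then $a_\sigma^2=m_\sigma>1$ and $B\simeq(m_\sigma,-t)$.
\item If $\chi(\sigma)=1$, then $a_\sigma\in\Q(\mu)$ and $\bar a_\sigma/a_\sigma$ is a root of unity. If also $t\neq3$, then either $a_\sigma\in\{1,\mu\}$, or $t=1$ and $a_\sigma=1\pm\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The finite group $G\subset\PGL_2(\R)$ is conjugate to a subgroup of $\mathrm{PO}_2(\R)$. So $B\otimes\R$ contains a pure quaternion of negative square on which $G$ acts by $\chi$. The $\chi$-eigenspace in the pure quaternions is defined over $\Q$, and having negative square is an open condition. This gives $\mu$.

If $\chi(\sigma)=-1$ then $a_\sigma$ anticommutes with $\mu$, so it is pure and $B\simeq(m_\sigma,-t)$. As $B$ is a division algebra, $m_\sigma\neq1$. If $\chi(\sigma)=1$ then $a_\sigma$ commutes with $\mu$, and (2) follows because $a\mapsto\bar a/a$ embeds $\Q(\mu)^\times/\Q^\times$ in $\Q(\mu)^\times$.
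\end{proof}

We fix such a $\mu$. In both cases, the roots of the reduced characteristic polynomial of $a_\sigma$ are $\sqrt{m_\sigma}$ times roots of unity.

\subsection{The Tate module and the field \texorpdfstring{$K$}{K}}\label{subsec:tate}
The $B_\ell$-module $V_\ell$ is free of rank one, so its commutant is isomorphic to $B_\ell^{\mathrm{op}}\simeq B_\ell$. The operator
\[
b_\sigma:=a_\sigma\sigma
\]
lies in this commutant. Thus $\sigma=a_\sigma^{-1}b_\sigma$, and the two factors commute. The four eigenvalues of $\sigma$ are the quotients of a root of the reduced characteristic polynomial of $b_\sigma$ by a root of that of $a_\sigma$.

\begin{lemma}\label{lem:form}
There is a nondegenerate quadratic form $Q$ on $V_\ell$ such that
\[
Q(\beta x)=\nrd(\beta)Q(x),\qquad Q(\sigma x)=\chi(\sigma)\varepsilon_\ell(\sigma)Q(x)
\]
for all $\beta\in B_\ell$ and $\sigma\in\Gal_\Q$. We have $\nrd(b_\sigma)=m_\sigma\varepsilon_\ell(\sigma)$, and complex conjugation is a reflection.
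\end{lemma}

\begin{proof}
Up to positive rational multiples, $A_{\Qbar}$ has a unique polarization whose Rosati involution induces $\beta\mapsto\mu^{-1}\bar\beta\mu$ on $B$; see \cite[Chapter III, \S1]{BC} or \cite[\S43.6]{Voight}. Its Galois conjugates have the same property and the same degree, so it is defined over $\Q$. Let $\langle\, ,\rangle$ be its Weil pairing. The form $\langle x,\mu y\rangle$ is symmetric and nondegenerate, and $Q(x)=\langle x,\mu x\rangle$ satisfies both identities.

Under an identification $V_\ell\simeq B_\ell$, the form $Q$ is a nonzero multiple of $\nrd$, and $b_\sigma$ is a right multiplication. So $b_\sigma$ multiplies $Q$ by $\nrd(b_\sigma)$, which gives $\nrd(b_\sigma)=m_\sigma\varepsilon_\ell(\sigma)$.

Suppose that a complex conjugation $c$ has $\chi(c)=1$. Since $c^2=1$, we have $a_c\in\{1,\mu\}$ and $b_c^2=a_c^2$. Take $\ell\mid D$. In the division algebra $B_\ell$, an element of square $1$ is $\pm1$, and an element of square $-t$ is pure because $\Q_\ell(\mu)$ is a quadratic field extension of $\Q_\ell$. In both cases $\nrd(b_c)=m_c$, which contradicts $\varepsilon_\ell(c)=-1$.
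\end{proof}

Let $K\subset L$ be the field cut out by $\chi$. By Lemma~\ref{lem:form} it is imaginary quadratic. By Lemma~\ref{lem:mu}, $G$ is dihedral of order $2n$ with $n\in\{1,2,3,4,6\}$, and $L/K$ is cyclic of degree $n$.

\subsection{Inertia and Frobenius}

\begin{proposition}\label{prop:local}
Let $\sigma$ be an element of $I_p$ or a Frobenius element at $p$, and put $q=1$ or $q=p$ accordingly. Write $m=m_\sigma$. There is an integer $s=s_\sigma$ with
\[
ms^2\leq4q
\]
such that, for all $\ell\neq p$, the reduced characteristic polynomial of $b_\sigma$ is $T^2-msT+mq$. The characteristic polynomial $f_\sigma\in\Z[T]$ of $\sigma$ on $V_\ell$ is independent of $\ell\neq p$, and:
\begin{enumerate}
\item if $a_\sigma=1$, then $f_\sigma=(T^2-sT+q)^2$ and $\sigma^2-s\sigma+q=0$;
\item if $a_\sigma=\mu$, then $f_\sigma=(T^2-q)^2+ts^2T^2$, and $\sigma^2=q$ when $s=0$;
\item if $\sigma$ is a reflection, then $f_\sigma=(T^2+q)^2-ms^2T^2$, and $\sigma^2=-q$ when $s=0$.
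\end{enumerate}
\end{proposition}

\begin{proof}
The algebra $B$ acts on the rational character group of the toric part of a semistable reduction of $A$. This space has dimension at most $2$, so it is zero. Hence $A$ has potentially good reduction, say $\tilde A/\overline{\F}_p$. By Serre and Tate \cite[\S2]{ST}, $I_p$ acts on $V_\ell$ through a finite group of automorphisms of $\tilde A$, and $\sigma$ acts as an endomorphism of $\tilde A$ which is independent of $\ell\neq p$. Its eigenvalues are algebraic integers all of whose absolute values are $\sqrt q$.

It follows that $b_\sigma\in\End^0(\tilde A)$. So $\trd(b_\sigma)$, which is half the trace on $V_\ell$, is rational and independent of $\ell$. Each eigenvalue of $b_\sigma$ is the product of $\sqrt m$, a root of unity and an eigenvalue of $\sigma$. Therefore $\trd(b_\sigma)^2/m$ is an integer at most $4q$. As $m$ is squarefree, $\trd(b_\sigma)=ms$ with $s\in\Z$ and $ms^2\leq4q$. The reduced norm is given by Lemma~\ref{lem:form}, and (1)--(3) follow from $\sigma=a_\sigma^{-1}b_\sigma$.
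\end{proof}

The prime-to-$p$ part of $N$ lies in $\bigoplus_{\ell\neq p}(V_\ell/T_\ell)^\sigma$. If $f_\sigma(1)\neq0$, the $\ell$-th summand has order equal to the $\ell$-part of $f_\sigma(1)$. It is killed by $g(1)$ whenever $g\in\Z[T]$ and $g(\sigma)=0$. We will use these facts without comment.

\begin{lemma}\label{lem:disc}
Let $\sigma$ be a Frobenius element at $p$, and write $m=m_\sigma$ and $s=s_\sigma$. If $p\nmid ms$, then $p\nmid D$ and no prime factor of $D$ splits in $\Q(\sqrt{m(ms^2-4p)})$.
\end{lemma}

\begin{proof}
Exactly one root of $T^2-msT+mp$ is a $p$-adic unit, so exactly two eigenvalues of $\sigma$ are. A power of $\sigma$ is the Frobenius endomorphism of a model of $\tilde A$ over a finite field, so $\tilde A$ is ordinary. Thus $B_p$ acts on the two-dimensional space $V_p\tilde A$, and $p\nmid D$. If $\ell\mid D$, the reduced characteristic polynomial of an element of the division algebra $B_\ell$ cannot have two distinct roots in $\Q_\ell$.
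\end{proof}

\subsection{Primes ramified in \texorpdfstring{$K$}{K}}

\begin{proposition}\label{prop:ramified}
If $p$ ramifies in $K$, then the prime-to-$p$ part of $N$ embeds in $(\Z/2\Z)^2$. If it has order $4$, then every reflection $\sigma\in I_p$ satisfies $\sigma^2=-1$ on $V_\ell$ for all $\ell\neq p$.
\end{proposition}

\begin{proof}
The group $I_p$ contains a reflection. For any such $\sigma$, we have $m_\sigma s_\sigma^2\leq4$ with $m_\sigma>1$ squarefree, so $m_\sigma s_\sigma^2\in\{0,2,3\}$. Hence $f_\sigma(1)=4-m_\sigma s_\sigma^2$ is $4$, $2$ or $1$. In the first case $\sigma^2=-1$, so the prime-to-$p$ part of $N$ is killed by $2$.
\end{proof}

Some prime ramifies in $K$, and $K$ is imaginary. We conclude:

\begin{corollary}\label{cor:K}
\begin{enumerate}
\item If an odd prime $\ell$ divides $|N|$, then $\ell\equiv3\pmod4$ and $K=\Q(\sqrt{-\ell})$, and the $2$-part of $N$ embeds in $(\Z/2\Z)^2$.
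\item If the $2$-part of $N$ does not embed in $(\Z/2\Z)^2$, then $N$ is a $2$-group and $K$ is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-2})$.
\end{enumerate}
\end{corollary}

\begin{remark}
For the Prym of a bielliptic Picard curve, $K=\Q(\sqrt{-3})$. So Corollary~\ref{cor:K} explains the absence of points of order $4$, which is proved in \cite[\S8.3]{LS} using bitangents. It also indicates where to look for such points.
\end{remark}

\section{Torsion points from Shimura curves}\label{sec:families}

\subsection{Level structures}\label{subsec:level}
We recall some standard facts; see \cite[Chapter III]{BC} and \cite[Chapter 43]{Voight}. Let $\calO\subset B$ be a maximal order and $\n\subset\calO$ a nonzero two-sided ideal. If $A$ is an abelian surface in characteristic zero with an action $\iota$ of $\calO$, then the geometric points of $A[\n]$ form a free $\calO/\n$-module of rank one. Let $X(\n)/\Q$ be the coarse moduli space of triples $(A,\iota,P)$, where $P$ generates $A[\n]$. It is a smooth projective connected curve. Its field of constants is $\Q(\zeta_e)$, where $\n\cap\Z=e\Z$. The curve $X=X(\calO)$ has no real points, and its orbifold Euler characteristic is $-\varphi(D)/6$.

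A complex point of $X(\n)$ is given by a pair $(J,P)$, where $J\in B\otimes\R$ satisfies $J^2=-1$ and $P$ generates $\n^{-1}/\calO$. The surface is $(B\otimes\R)/\calO$, with complex structure given by right multiplication by $J$. The pairs are taken modulo
\[
(J,P)\sim(\gamma^{-1}J\gamma,P\gamma)\qquad(\gamma\in\calO^\times),
\]
and complex conjugation sends $(J,P)$ to $(-J,P)$. The elements $J$ form two half-planes, which we label by $\sgn(J)=\pm1$. The geometric components of $X(\n)$ are the fibres of the invariant $\sgn(J)\nrd(\n)\nrd(P)\in(\Z/e\Z)^\times$.

If $a\in B^\times$ normalizes $\calO$, write $[a]$ for its class in $\Aut(\calO)\subset B^\times/\Q^\times$. It acts on $X(\n)$ over $\Q$, by keeping $(A,P)$ and replacing $\iota$ with $\beta\mapsto\iota(a^{-1}\beta a)$. On complex points,
\begin{equation}\label{eq:action}
[a](J,P)=(aJa^{-1},aPa^{-1}).
\end{equation}
In particular, $[a]$ multiplies the invariant above by the sign of $\nrd(a)$.

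\subsection{Three curves of genus zero}\label{subsec:genus0}
For the rest of this section $D=6$. As in \cite[\S4.1]{LS}, let $B$ have generators $i,j$ with $i^2=-3$, $j^2=2$ and $ij=-ji$. Put $\omega=(i-1)/2$ and $\calO=\Z[\omega]\oplus\Z[\omega]j$. The elements
\[
k=ij,\qquad u=i+j,\qquad v=(1+u)k/2=-i+(\omega-1)j
\]
of $\calO$ satisfy $k^2=6$, $u^2=-1$, $v^2=3$, $uk=-ku$ and $uv=-vu$. All of $\omega,i,j,k,u,v$ normalize $\calO$, as their norms divide $6$. We consider the three pairs $(\n,H)$, with $H\subset\Aut(\calO)$, listed in Table~\ref{table}.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c|c}
$\n$ & $H$ & $|H|$ & $|(\calO/\n)^\times|$ & constants of $X(\n)$ & $(\calO/\n)^H$\\ \hline
$j^3\calO$ & $\langle[i],[j]\rangle$ & $4$ & $48$ & $\Q(\sqrt{-1})$ & $\Z/2\Z\times\Z/4\Z$\\
$j^3\calO$ & $\langle[\omega],[i],[j]\rangle$ & $12$ & $48$ & $\Q(\sqrt{-1})$ & $\Z/4\Z$\\
$k\calO$ & $\langle[u],[v]\rangle$ & $4$ & $24$ & $\Q(\sqrt{-3})$ & $\Z/2\Z\times\Z/6\Z$
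\end{tabular}
\medskip
\caption{Level structures and their invariants.}\label{table}
\end{table}

To check the last column, note first that
\begin{equation}\label{eq:Omodn}
\calO/j^3\calO=\Z[\omega]/4\oplus(\Z[\omega]/2)j.
\end{equation}
Here $[i]$ acts trivially, $[j]$ conjugates both coefficients, and $[\omega]$ fixes the first coefficient and multiplies the second by a primitive cube root of unity. Next, $\calO/k\calO\simeq\F_4\times\F_9$. The unit $u$ acts trivially on this commutative ring. The element $v$ is a unit at $2$ and a uniformizer at $3$, so $[v]$ acts trivially on $\F_4$ and nontrivially on $\F_9$.

A root of unity $\gamma\neq1$ in $\calO$ has $0<\nrd(\gamma-1)\leq4<\nrd(\n)$, so $\gamma\not\equiv1\pmod\n$. Hence the triples $(A,\iota,P)$ have no nontrivial automorphisms, and $X(\n)$ is a fine moduli space.

The group $H$ acts freely outside a finite set. To see this, suppose that $[a]\in H$ fixes a point $(J,P)$ for which $J$ commutes with no element of $B\setminus\Q$; this condition excludes only countably many points. Then \eqref{eq:action} shows that, after scaling, $a\in\calO^\times$ and $aP=P$. So $a$ is a root of unity congruent to $1$ modulo $\n$, and $a=1$.

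We will need one CM point.

\begin{lemma}\label{lem:CM}
If $\n$ is $2\calO$ or $j^3\calO$, then every point $(u,P)$ of $X(\n)$ is defined over $\Q(\sqrt{-1})$.
\end{lemma}

\begin{proof}
Let $E$ be the curve $y^2=x^3+4x$ over $\Q(\sqrt{-1})$, and identify $\End(E)$ with $\Z[u]$ so that $u$ acts on $\Lie(E)$ by $\sqrt{-1}$. Twice the point $(2,4)$ is $(0,0)$, which generates $E[1+u]$. So $(2,4)$ generates the $\Z[u]$-module $E[(1+u)^3]$, and all points of this module are defined over $\Q(\sqrt{-1})$. The surface $A_0=\calO\otimes_{\Z[u]}E$ and its $\calO$-action are defined over $\Q(\sqrt{-1})$, and they correspond to $J=u$. As $j^3\calO=(1+u)^3\calO$, we have $A_0[j^3\calO]=\calO\otimes_{\Z[u]}E[(1+u)^3]$. This group contains $A_0[2]$, and its points are defined over $\Q(\sqrt{-1})$.
\end{proof}

\begin{proposition}\label{prop:P1}
For each row of Table~$\ref{table}$, the curve $Y=X(\n)/H$ is isomorphic to $\PP^1_\Q$.
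\end{proposition}

\begin{proof}
The curve $X(\n)$ has two geometric components, which are exchanged by $[j]$ or by $[v]$. So $Y$ is geometrically connected.

Put $\nu=i$ in the first two rows and $\nu=u$ in the third. The element $[\nu]$ acts trivially on $\calO/\n$, and $\nu$ anticommutes with the generator $j^3$ or $k$ of $\n$. So $[\nu]$ acts as $-1$ on $\n^{-1}/\calO$. Since $(J,-P)\sim(J,P)$, it fixes every point $(J,P)$ with $J\in\R\nu$. The two such values of $J$ are inequivalent, because $X(\R)=\varnothing$. The stabilizer of $J$ in $\calO^\times$ has order $6$ for $\nu=i$ and order $4$ for $\nu=u$. So we have found $2\cdot48/6=16$ fixed points when $\n=j^3\calO$, and $2\cdot24/4=12$ when $\n=k\calO$.

The map $X(\n)\to X$ has degree $\frac12|(\calO/\n)^\times|$, so $X(\n)(\C)$ has Euler characteristic $-8$ or $-4$ respectively. By Riemann--Hurwitz, its quotient by the involution $[\nu]$ has Euler characteristic at least $4$ in both cases. This quotient has two components, so both have genus zero. Hence $Y$ has genus zero, and it remains to find a point of odd degree on it.

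Suppose $\n=j^3\calO$. The element $k/4=ij^{-3}$ generates $\n^{-1}/\calO$. By Lemma~\ref{lem:CM}, the point $x_0=(u,k/4)$ is defined over $\Q(\sqrt{-1})$. Its complex conjugate is $(-u,k/4)=[k]x_0$. As $[k]\in H$, the image of $x_0$ in $Y$ is rational.

Suppose $\n=k\calO$. Then $[u]$ acts trivially on $X$, and $[v]$ acts as the Atkin--Lehner involution $w_3$. The function field of $X$ is $\Q(\xi,\eta)$, where $\xi^2=-T$ and $\eta^2=3(T-1)$ for a coordinate $T$ on the full Atkin--Lehner quotient, and $w_3(\xi,\eta)=(-\xi,-\eta)$; see \cite[\S3.1]{Elkies} and \cite[\S6.4]{LS}. So $X$ is the conic $3\xi^2+\eta^2+3=0$. The map $X(\n)\to X_{\Q(\sqrt{-3})}$ has degree $6$, and $[v]$ conjugates $\sqrt{-3}$ while $[u]$ fixes it. Passing to quotients, we obtain a map of degree $3$ from $Y$ to the twist of $X$ by $w_3$ and $\Q(\sqrt{-3})$. This twist is the conic $3\xi^2+\eta^2=1$. The fibre above its rational point $(0,1)$ is a divisor of odd degree on $Y$.
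\end{proof}

\subsection{Infinite families}

\begin{proposition}\label{prop:families}
Each of the following holds for infinitely many geometrically simple quaternionic surfaces $A$, pairwise non-isomorphic over $\Qbar$:
\begin{enumerate}
\item $\End(A_{\Qbar})\simeq\calO$ and $A(\Q)_{\tors}\simeq\Z/2\Z\times\Z/4\Z$;
\item $\End(A_{\Qbar})\simeq\calO$ and $A(\Q)_{\tors}\simeq\Z/4\Z$;
\item $\End(A_{\Qbar})\simeq\calO$ and $A(\Q)_{\tors}$ contains $\Z/2\Z\times\Z/6\Z$;
\item $A(\Q)_{\tors}\simeq(\Z/2\Z)^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a row of Table~\ref{table}. The action of $H$ changes only $\iota$, so it lifts to the universal pair $(\mathcal A,P)$ over $X(\n)$. This pair therefore descends to the dense open set $Y^\circ\subset Y$ over which $H$ acts freely. For $y\in Y^\circ(\Q)$ we obtain an abelian surface $A/\Q$ and a point $P\in A(\Q)$. A point $x\in X(\n)(\Qbar)$ above $y$ gives an embedding $\calO\subset\End(A_{\Qbar})$. The Galois conjugates of $x$ lie in $Hx$, so $\calO$ is Galois-stable and $G\subset H$. As $P$ is rational, $\beta\mapsto\beta P$ is an isomorphism of Galois modules
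\[
\calO/\n\simeq A[\n].
\]
In particular $A(\Q)$ contains $(\calO/\n)^H$.

The curve $X$ has only finitely many CM points of bounded degree \cite[\S2.4]{Elkies}. So for all but finitely many $y$, the surface $A$ is geometrically simple, and $\End(A_{\Qbar})=\calO$ by maximality. Such a surface underlies only finitely many points of $X(\n)(\Qbar)$. Thus every infinite subset of $Y^\circ(\Q)$ gives infinitely many $\Qbar$-isomorphism classes. With Proposition~\ref{prop:P1}, this proves (3).

Now let $\n=j^3\calO$. Consider the map $X(4\calO)\to X(\n)$ given by $(A,\iota,P')\mapsto(A,\iota,jP')$. The curve $X(4\calO)$ is irreducible over $\Q$. By Hilbert's irreducibility theorem, there are infinitely many $y\in Y^\circ(\Q)$ such that $\Gal_\Q$ acts transitively on the fibre of $X(4\calO)\to Y$ above $y$. For such $y$ we have $G=H$, and $\Gal_L$ permutes the four points $P'\in A[4]$ with $jP'=P$ transitively.

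We claim that a point $R\in A[2^\infty]$ with at most two Galois conjugates lies in $A[\n]$. The finite $\calO$-submodules of $A[2^\infty]$ are the groups $A[j^r]$. So if $R\notin A[\n]$, then $P'=\beta R$ for some $\beta\in\calO$. But then $P'$ has at most two conjugates over $L$, a contradiction.

By the claim, the $2$-part of $A(\Q)_{\tors}$ is exactly $(\calO/\n)^H$. Corollary~\ref{cor:K}(2) shows that there is no odd torsion. This proves (1) and (2).

For (4), take $H=\langle[i],[j]\rangle$ and $A'=A/\langle2P\rangle$. A point of $A$ with rational image in $A'$ has at most two conjugates. So the $2$-part of $A'(\Q)_{\tors}$ is $(\calO/(\n+2\Z))^H$. By \eqref{eq:Omodn}, this is $(\Z/2\Z)^3$, with basis $1,2\omega,j$. Again there is no odd torsion. Each $A'_{\Qbar}$ is $2$-isogenous to only finitely many surfaces, so the $A'$ fall into infinitely many $\Qbar$-isomorphism classes.
\end{proof}

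\subsection{Geometrically split surfaces}

\begin{example}\label{ex:split}
Let $E/\Q$ be an elliptic curve with geometric CM by a field $F$, and let $m>0$ be an integer. The group $\Gal_\Q$ acts entrywise on $\End^0(E^2_{\Qbar})=\Mat_2(F)$. So it preserves the quaternion algebra
\[
\left\{\begin{pmatrix}\alpha&m\beta\\ \bar\beta&\bar\alpha\end{pmatrix}:\alpha,\beta\in F\right\}.
\]
For $(F,m)=(\Q(\sqrt{-3}),2)$ or $(\Q(\sqrt{-1}),3)$, this algebra has discriminant $6$. Then every surface isogenous to $E^2$ over $\Q$ is quaternionic. The curves
\[
E_1\colon y^2=x^3+1,\qquad E_2\colon y^2=x^3-x,\qquad E_3\colon y^2=x^3+4x
\]
have rational torsion subgroups $\Z/6\Z$, $(\Z/2\Z)^2$ and $\Z/4\Z$, and $E_2$ is isogenous to $E_3$. So $E_2^2$, $E_2\times E_3$, $E_3^2$ and $E_1^2$ realize the four groups in parts (3) and (4) of Theorem~\ref{thm:main}.
\end{example}

\section{Classifying rational torsion in quaternionic surfaces}\label{sec:classify}

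We return to an arbitrary quaternionic surface $A$, with the notation of \S\ref{sec:galois}. The endomorphism $\mu$ and the Weil pairing give isomorphisms of Galois representations
\begin{equation}\label{eq:symmetries}
V_\ell\simeq V_\ell\otimes\chi,\qquad V_\ell\simeq V_\ell^\vee\otimes\varepsilon_\ell.
\end{equation}
The semisimplification $A[\ell]^{\mathrm{ss}}$ inherits both symmetries.

\subsection{Eliminating primes \texorpdfstring{$\ell\geq5$}{at least 5}}

\begin{proposition}\label{prop:large}
No prime $\ell\geq5$ divides $|N|$.
\end{proposition}

\begin{proof}
Suppose that $\ell$ does. By Corollary~\ref{cor:K}, $\ell\geq7$ and $K=\Q(\sqrt{-\ell})$ is ramified only at $\ell$. Modulo $\ell$, the characters $1$, $\chi$, $\varepsilon_\ell$ and $\chi\varepsilon_\ell$ are distinct. By \eqref{eq:symmetries} they all occur in $A[\ell]^{\mathrm{ss}}$, which is therefore their sum. So for $p\neq\ell$, the image of $I_p$ in $\GL(T_\ell)$ is a finite $\ell$-group. It is trivial, since $\GL_4(\Q_\ell)$ has no element of order $\ell\geq7$. Thus $L/\Q$ is unramified at all primes $p\neq\ell$.

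Let $\phi$ be a Frobenius element at $2$. If $\phi$ is a reflection, then $\ell$ divides $f_\phi(1)=9-m_\phi s_\phi^2$, which lies between $1$ and $9$. So $\ell=7$, which is impossible since $2$ splits in $\Q(\sqrt{-7})$. Hence $\chi(\phi)=1$ and $\ell\equiv7\pmod8$. The trace of $\phi$ is an integer congruent to $1+1+2+2=6$ modulo $\ell$, and its absolute value is at most $4\sqrt2<6$. So $\ell=7$ and the trace is $-1$.

As $7\nmid|G|$, the inertia group at $7$ in $G$ is cyclic. It contains a reflection, so it has order $2$. Therefore $L/K$ is an unramified cyclic extension. Since $\Q(\sqrt{-7})$ has class number one, $L=K$. Then $a_\phi=1$, and the trace of $\phi$ is the even number $2s_\phi$, a contradiction.
\end{proof}

\subsection{Groups of order divisible by \texorpdfstring{$3$}{3}}

\begin{proposition}\label{prop:three}
If $3$ divides $|N|$, then $N$ embeds in $(\Z/6\Z)^2$.
\end{proposition}

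\begin{proof}
By Corollary~\ref{cor:K}, $K=\Q(\sqrt{-3})$ and the prime-to-$3$ part of $N$ embeds in $(\Z/2\Z)^2$. A Frobenius element $\phi$ at $2$ is a reflection, so $f_\phi(1)=9-m_\phi s_\phi^2\geq1$. If $s_\phi\neq0$, the $3$-part of $N$ has order $3$. If $s_\phi=0$, it has order at most $9$, and it is killed by $3$ because $\phi^2=-2$.
\end{proof}

\begin{proposition}\label{prop:66}
If $A$ is geometrically simple, then $N\not\simeq(\Z/6\Z)^2$.
\end{proposition}

\begin{proof}
Suppose that $N\simeq(\Z/6\Z)^2$. Then $K=\Q(\sqrt{-3})$, and \eqref{eq:symmetries} gives $A[3]^{\mathrm{ss}}\simeq1^{\oplus2}\oplus\chi^{\oplus2}$. So for $p\neq3$, the group $I_p$ acts on $T_3$ through a $3$-group.

Let $\sigma\in I_3$ be a reflection. By Proposition~\ref{prop:ramified}, $\sigma^2=-1$ on $T_2$ and $f_\sigma(1)=4$. So on $A[2]$ we have $(\sigma-1)^2=0$ and $\ker(\sigma-1)=N[2]$. It follows that $\sigma$ acts trivially on $W=A[2]/N[2]$.

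Let $S$ be the image of $\Gal_\Q$ in $\GL(W)\simeq S_3$, and suppose that $3$ divides $|S|$. An element acting on $W$ with order $3$ has characteristic polynomial $(T+1)^2(T^2+T+1)$ on $A[2]$. On the other hand, elements of $\Gal_L$ commute with $B$, so their characteristic polynomials are squares. Hence the image of $\Gal_L$ is a normal $2$-subgroup of $S$, and so it is trivial. Then $S$ is a quotient of the dihedral group $G$ in which the reflection $\sigma$ becomes trivial. This forces $|S|\leq2$, a contradiction.

So $S$ is a $2$-group, and the image of $\Gal_\Q$ in $\GL(T_2)$ is pro-$2$. Together with the first paragraph, this shows that $A$ has good reduction at all $p\geq5$ and is tamely ramified at $2$ and $3$. Its conductor therefore divides $2^43^4$. It also shows that $L/\Q$ is a $2$-extension unramified at all primes $p\neq3$. The only quadratic subfield of $L$ is then $K$, so $|G|=2$ and $\End^0(A)$ is a real quadratic field.

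By modularity \cite{Ribet,KW}, $A$ is isogenous to the abelian variety attached to a newform in $S_2(\Gamma_0(M))$ for some $M$, and the conductor of $A$ is $M^2$ \cite{Carayol}. So $M\mid36$ and $A$ is an isogeny factor of $J_0(36)$. But $X_0(36)$ has genus one.
\end{proof}

\subsection{Eliminating points of order \texorpdfstring{$8$}{8}}
Suppose that $8$ divides $|N|$. By Corollary~\ref{cor:K}, $N$ is a $2$-group and $K$ is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-2})$. Let $\phi$ be a Frobenius element at $3$ in the first case and at $5$ in the second. In both cases $\phi$ is a reflection.

\begin{lemma}\label{lem:eight}
The group $A[2^\infty]^\phi$ has order at most $16$, and one of the following holds:
\begin{enumerate}
\item[(a)] $K=\Q(\sqrt{-1})$ and $\phi^2=-3$;
\item[(b)] $K=\Q(\sqrt{-1})$, $m_\phi=2$ and $s_\phi=\pm2$;
\item[(c)] $K=\Q(\sqrt{-2})$, $m_\phi=5$ and $\phi^2=5$;
\item[(d)] $K=\Q(\sqrt{-2})$, $m_\phi=3$, and every Frobenius element at $3$ acts trivially on $B$.
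\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=m_\phi$ and $s=s_\phi$. If $K=\Q(\sqrt{-1})$, then $8$ divides $f_\phi(1)=16-ms^2$, where $ms^2\leq12$. So $ms^2$ is $0$ or $8$, which gives (a) or (b).

If $K=\Q(\sqrt{-2})$, then $8$ divides $f_\phi(1)=36-ms^2$, where $ms^2\leq20$. Since $m>1$ is squarefree, $s=\pm2$ and $m\in\{3,5\}$. In all cases $f_\phi(1)\in\{8,16,24\}$, which proves the first assertion. If $m=5$, then $(b_\phi\mp5)^2=0$. The centralizer of $B$ in $\End^0(\tilde A)$ embeds in the division algebra $B_\ell$ for any $\ell\mid D$ other than $5$. So $b_\phi=\pm5$ and $\phi^2=5$.

Finally let $m=3$, so that $B\simeq(3,-t)$. Then $t\neq3$, and $D=6$ if $t=1$. Let $\psi$ be a Frobenius element at $3$. As $3$ splits in $K$, Lemma~\ref{lem:mu}(2) lists the possible $a_\psi$. If $a_\psi=\mu$, then $8$ divides $4+ts_\psi^2\leq16$, so $t=1$ and $s_\psi=\pm2$. This contradicts Lemma~\ref{lem:disc}, since $3\mid D$. If $t=1$ and $a_\psi=1\pm\mu$, then $2s_\psi^2\leq12$, and $3\mid s_\psi$ by Lemma~\ref{lem:disc}. So $s_\psi=0$, and the eigenvalues of $\psi$ are $\pm\sqrt{-6}/(1\pm\sqrt{-1})$. Then $f_\psi=T^4+9$, and $f_\psi(1)=10$ is not divisible by $8$. Hence $a_\psi=1$.
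\end{proof}

\begin{proposition}\label{prop:two}
If $8$ divides $|N|$, then $|N|\leq16$ and $4N=0$.
\end{proposition}

\begin{proof}
The bound on $|N|$ follows from Lemma~\ref{lem:eight}. In cases (a) and (c) the relation satisfied by $\phi$ gives $4N=0$. In case (d), let $\psi$ be a Frobenius element at $3$. By Proposition~\ref{prop:local}(1), $N$ is killed by $4-s_\psi$, which lies between $1$ and $7$. So $4N=0$.

In case (b), $B\simeq(2,-t)$. Let $\ell$ be an odd prime factor of $D$. Then $\ell\mid t$, and $\ell$ is inert in $\Q(\sqrt2)$. By Lemma~\ref{lem:disc} applied to $\phi$, it is also inert in $\Q(\sqrt{-2})$. So $\ell\equiv5\pmod8$, and in particular $t\geq5$.

Suppose that $N$ has an element of order $8$, and let $\psi$ be a Frobenius element at $5$. Then $\chi(\psi)=1$, so $a_\psi\in\{1,\mu\}$. If $a_\psi=1$, then $8\mid6-s_\psi$ and $|s_\psi|\leq4$, so $s_\psi=-2$. By Lemma~\ref{lem:disc}, $\ell$ does not split in $\Q(\sqrt{-1})$, a contradiction. If $a_\psi=\mu$, then $8\mid16+ts_\psi^2$. So $8\ell$ divides $ts_\psi^2\leq20$, and $s_\psi=0$. Then $\psi^2=5$ and $4N=0$, again a contradiction.
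\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:simple}}
By Propositions~\ref{prop:large}, \ref{prop:three} and~\ref{prop:two}, either $N$ embeds in $(\Z/6\Z)^2$, or $4N=0$ and $|N|\leq16$. The groups satisfying one of these conditions are the fifteen in Theorem~\ref{thm:main}. Proposition~\ref{prop:66} gives the first sentence of Theorem~\ref{thm:simple}.

The groups \eqref{eq:LS} are realized by infinitely many $\Qbar$-isomorphism classes of Pryms \cite[Theorem 1.1]{LS}. All but finitely many of these classes have as geometric endomorphism ring the maximal order of discriminant $6$ \cite[\S\S6.1, 6.4]{LS}. Proposition~\ref{prop:families} realizes $\Z/4\Z$, $\Z/2\Z\times\Z/4\Z$ and $(\Z/2\Z)^3$. It also realizes $\Z/2\Z\times\Z/6\Z$, because the only group on our list which properly contains it is $(\Z/6\Z)^2$, and this is excluded by Proposition~\ref{prop:66}. Example~\ref{ex:split} realizes the remaining four groups. \qed

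\section{Classifying rational torsion for maximal orders}\label{sec:maximal}

In this section $\End(A_{\Qbar})=\calO$ is a maximal order in $B$. We will use the following results of Laga, Schembri, Shnidman and Voight, stated in our notation.

\begin{proposition}\label{prop:LSSV}
\begin{enumerate}
\item For every $\sigma$, we have $a_\sigma\in\calO$ and $m_\sigma\mid D$.
\item The group $N$ is not $(\Z/2\Z)^4$. If $|G|=2$, that is, if $A$ is of $\GL_2$-type, then $8\nmid|N|$.
\item Suppose that $|G|\geq4$ and $(\calO/2\calO)^G$ has order $8$. Then $D$ is even and $|G|=4$. For each $\sigma$ acting nontrivially on $\calO$, the integer $a_\sigma^2$ is $\equiv3\pmod4$, and the centralizer of $a_\sigma$ in $\calO/2\calO$ has order $8$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite[\S2.1]{LSSV} for (1), \cite[Theorems 1.3 and 1.4]{LSSV} for (2), and \cite[\S2.3]{LSSV} for (3).
\end{proof}

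\subsection{Eliminating groups of order \texorpdfstring{$16$}{16}}

\begin{proposition}\label{prop:sixteen}
We have $|N|\neq16$.
\end{proposition}

\begin{proof}
Suppose that $|N|=16$. Let $\phi$ be as in Lemma~\ref{lem:eight}, and put $a=a_\phi$. That lemma gives $N=A[2^\infty]^\phi$. As $a\in\calO$ commutes with $\phi$, it follows that $aN\subset N$.

By Proposition~\ref{prop:LSSV}(2), $L\neq K$. Choose $\sigma\in\Gal_K$ whose image in $G$ has order $r\in\{2,3\}$. Since $a$ anticommutes with $\mu$, we have $\sigma a\sigma^{-1}=\zeta a$, where $\zeta=\bar a_\sigma/a_\sigma$ is a primitive $r$-th root of unity in $\Q(\mu)$. Thus $\sum_{e=0}^{r-1}\sigma^ea\sigma^{-e}=0$. For $x\in N$, both $x$ and $ax$ are rational, so this relation gives $rax=0$. As $N$ is a $2$-group, we conclude that $2aN=0$.

By Proposition~\ref{prop:LSSV}(2), $N\not\subset A[2]$. So $m_\phi$ is even. Hence $D$ is even, and $a$ is a uniformizer at the two-sided prime $\mathfrak P\subset\calO$ above $2$. Now $N$ lies in $A[\mathfrak P^3]$ but not in $A[\mathfrak P^2]$, so it contains a generator of $A[\mathfrak P^3]$. Therefore $N\simeq(\calO/\mathfrak P^3)^G$. But conjugation by $a$ acts nontrivially on each of the three graded pieces $\mathfrak P^e/\mathfrak P^{e+1}\simeq\F_4$ of $\calO/\mathfrak P^3$. So it has at most $8$ fixed points, a contradiction.
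\end{proof}

\subsection{Restricting the discriminant for \texorpdfstring{$(\Z/2\Z)^3$}{(Z/2Z)\textasciicircum 3}}\label{subsec:222}
In this subsection and the next, we assume that $N\simeq(\Z/2\Z)^3$.

\begin{lemma}\label{lem:222}
The group $N$ contains a generator $P$ of the $\calO$-module $A[2]$, and the conclusions of Proposition~$\ref{prop:LSSV}(3)$ hold. In particular $t\equiv1\pmod4$, and $m_\sigma\equiv3\pmod4$ for every reflection $\sigma$. Moreover $K=\Q(\sqrt{-1})$.
\end{lemma}

\begin{proof}
A subgroup of $\calO/2\calO$ containing no unit has order at most $4$. Indeed, if $D$ is even, the non-units form an ideal of order $4$. If $D$ is odd, such a subgroup is totally isotropic for the nondegenerate quadratic form $\det$ on $\Mat_2(\F_2)$. So $P$ exists, and $A[2]\simeq\calO/2\calO$ as Galois modules. By Proposition~\ref{prop:LSSV}(2) we have $|G|\geq4$, so Proposition~\ref{prop:LSSV}(3) applies.

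If $K\neq\Q(\sqrt{-1})$, we are in case (d) of Lemma~\ref{lem:eight}, since $m_\phi\equiv3\pmod4$. Then $3=m_\phi$ divides $D$. On the other hand, the Frobenius elements at $3$ topologically generate the decomposition group, so $\calO$ is defined over $\Q_3$. Thus $B_3$ acts on the two-dimensional space $\Lie(A)\otimes\Q_3$, which contradicts $3\mid D$.
\end{proof}

\begin{proposition}\label{prop:reciprocity}
No prime $\ell\equiv1\pmod4$ divides $D$.
\end{proposition}

\begin{proof}
If $t=1$, this holds because $B$ contains $\Q(\sqrt{-1})$. So assume that $t\geq5$. Then $\sigma\mapsto m_\sigma$ embeds $G$ in $\Q^\times/\Q^{\times2}$, and every $m_\sigma$ is odd.

We first show that $I_2$ does not surject onto $G$. Otherwise there is a Frobenius element $\psi$ at $2$ with $a_\psi=1$. As $D$ is even, Lemma~\ref{lem:disc} gives $s_\psi\in\{0,\pm2\}$, so $b_\psi^4=\pm4$. Let $\mathcal B$ be the centralizer of $B$ in $\End^0(\tilde A)$, where $\tilde A$ is the reduction at $2$. The map $\sigma\mapsto b_\sigma$ is a homomorphism from the group generated by $I_2$ and $\psi$ to $\mathcal B^\times/\Q^\times$. Its image $\Gamma$ is finite, being generated by a finite normal subgroup and an element of finite order. Elements of $\mathcal B$ have rational traces, so $\Gamma$ embeds in $B_3^\times/\Q_3^\times\subset\PGL_2(\Qbar_3)$. Like every finite subgroup of $\PGL_2$ in characteristic zero, it is generated by two elements. But the reduced norm maps $\Gamma$ onto the subgroup of $\Q^\times/\Q^{\times2}$ generated by $2$ and the $m_\sigma$, which is isomorphic to $(\Z/2\Z)^3$. This is a contradiction.

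Since $2$ ramifies in $K$, the image of $I_2$ in $G$ is therefore generated by a reflection $[a]$, with $a^2=m$ say. Its fixed field is unramified at $2$, so it is $\Q(\sqrt d)$ with
\[
d=\prod_{p\mid d}p^*,\qquad p^*=(-1)^{(p-1)/2}p,
\]
where the primes $p$ are odd. The operators $\sqrt d\,a$ and $\sqrt{-1}\,\mu$ on $\Lie(A)\otimes\Qbar$ are Galois-invariant, so they act on the two-dimensional $\Q$-vector space $\Lie(A)$. They anticommute and have squares $md$ and $t$. So the algebra $(md,t)$ is split. For $\ell\equiv1\pmod4$, the element $-1$ is a square in $\Q_\ell$, and we obtain
\begin{equation}\label{eq:hilbert}
(m,-t)_\ell=(d,-t)_\ell=\prod_{p\mid d}(p^*,-t)_\ell.
\end{equation}
As $B\simeq(m,-t)$, it suffices to show that each factor on the right is $1$.

Let $p\mid d$. Since $A[2]\simeq\calO/2\calO$ and $|G|=4$, the group $I_p$ acts on $T_2$ through a $2$-group. So it acts tamely, through a cyclic group. Let $\sigma\in I_p$ map to a generator. The prime $p$ ramifies in $L$ but not in $K$, so $a_\sigma=\mu$. From $ts_\sigma^2\leq4$ we get $s_\sigma=0$. Hence, for every prime $\ell'\neq p$, the element $\sigma$ acts on $V_{\ell'}$ as an involution which preserves $Q$ and has characteristic polynomial $(T^2-1)^2$.

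Thus $V_{\ell'}^{I_p}$ is a plane on which $Q$ is nondegenerate, and it is stable under $\mu$. It equals $\Q_{\ell'}[\mu]x$ for any of its vectors $x$ with $Q(x)\neq0$. A Frobenius element at $p$ preserves this plane and multiplies $Q$ by $p^*$, by Lemma~\ref{lem:form}. So it sends $x$ to $\beta x$ for some $\beta\in\Q_{\ell'}[\mu]$ of norm $p^*$. This proves that $(p^*,-t)_{\ell'}=1$ for all primes $\ell'\neq p$. If $p\equiv1\pmod4$ then $p^*>0$, and Hilbert reciprocity gives $(p^*,-t)_p=1$ as well. So every factor in \eqref{eq:hilbert} is $1$.
\end{proof}

\subsection{The Shimura curve of level \texorpdfstring{$2$}{2}}
Let $C=X(2\calO)$, in the notation of \S\ref{subsec:level}. It is geometrically connected. As $D$ is even, $(\calO/2\calO)^\times\simeq\F_4\rtimes\F_4^\times$ is the alternating group $A_4$. It acts faithfully on $C$ over $\Q$ by $c\cdot(J,P)=(J,cP)$, with quotient $X$. The only roots of unity in $1+2\calO$ are $\pm1$, so $C$ has no elliptic points. Its Euler characteristic is therefore $-12\varphi(D)/6$, and its genus is $1+\varphi(D)$.

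The rational generator $P$ of Lemma~\ref{lem:222} gives a point $x=(A,\iota,P)\in C(L)$ such that
\begin{equation}\label{eq:conj}
\sigma(x)=[a_\sigma]x\qquad(\sigma\in\Gal_\Q).
\end{equation}

\begin{proposition}\label{prop:finite}
For each $D\neq6$, there are only finitely many possibilities for $A_{\Qbar}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:222} and Proposition~\ref{prop:reciprocity}, $D$ has a prime factor $\geq7$. So $C$ has genus at least $7$. The centralizer of $\mu$ in $\calO/2\calO$ has order $8$, so it does not contain all twelve units. Hence $[\mu]$ is an involution of $C$ which does not commute with $A_4$, and it has a conjugate different from itself. If $g$ is the genus of $C/[\mu]$, the Castelnuovo--Severi inequality for these two involutions gives $7\leq4g+1$. So $g\geq2$.

By \eqref{eq:conj}, the image of $x$ in $C/[\mu]$ is defined over $\Q(\sqrt{-1})$. The curve $C$ depends only on $D$ and has finitely many involutions, so the result follows from Faltings' theorem \cite{Faltings}.
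\end{proof}

\begin{proposition}\label{prop:six}
We have $D\neq6$.
\end{proposition}

\begin{proof}
Suppose that $D=6$, and identify $\calO$ with the order of \S\ref{subsec:genus0}. The curve $C$ has genus $3$. Since $i\equiv1\pmod{2\calO}$, the involution $h=[i]$ fixes the $2\cdot12/3=8$ points $(J,P)$ with $J\in\R i$. It is nontrivial, since it induces $w_3$ on $X$. So $C$ is geometrically hyperelliptic, with hyperelliptic involution $h$.

By Lemma~\ref{lem:222} and Proposition~\ref{prop:LSSV}(1), $G=\langle[\mu],[a]\rangle$ with $\mu^2=-1$ and $a^2=3$. The classes $c_1,c_2,c_3$ of $\mu,a,\mu a$ modulo $2\calO$ are the three involutions of $A_4$. By \eqref{eq:action}, if $\gamma\in\calO^\times$ then $[\gamma]$ acts on $C$ as the class of $\gamma$ in $A_4$. Both $a$ and $i$ generate the prime of $\calO$ above $3$, so $a=i\gamma$ for a unit $\gamma\equiv a\pmod{2\calO}$. Therefore
\begin{equation}\label{eq:Gaction}
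[\mu]=c_1,\qquad[a]=hc_2\qquad\text{on }C.
\end{equation}

We now find equations for $C$. The group $A_4$ acts faithfully on $\mathrm{H}^0(C,\Omega^1)$, so this is its standard three-dimensional representation over $\Q$. Choose a basis $x_1,x_2,x_3$ which is permuted cyclically by an element of order $3$, and such that $c_r$ fixes $x_r$ and negates the other two. Let $y$ span the line on which $h=-1$ in the space of quadratic differentials. These sections embed $C$ in $\PP(1,1,1,2)$, where it is cut out by a quadric in the $x_r$ and an equation expressing $y^2$ as a quartic in the $x_r$. As $A_4$ has no nontrivial character with values in $\Q^\times$, it fixes $y$ and the quadric. By averaging, we may take the quartic to be invariant too. So $C$ is given by
\[
x_1^2+x_2^2+x_3^2=0,\qquad y^2=\kappa(x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2)
\]
for some $\kappa\in\Q^\times$. The fixed points of $c_r$ are the points with $x_r=0$. The functions $z=x_2/x_3$ and $w=y/x_3^2$ satisfy
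\[
w^2=-\kappa(z^4+z^2+1).
\]

By Lemma~\ref{lem:CM}, the point $(J,P)=(u,1/2)$ is defined over $\Q(\sqrt{-1})$. It is fixed by the class of $u$, an involution of $A_4$. So $c_1$ also has a fixed point over $\Q(\sqrt{-1})$. At that point $z^2=-1$ and $w^2=-\kappa$. Hence $\kappa\in\pm\Q^{\times2}$.

As $A$ is geometrically simple, the only automorphisms of $(A,\iota)$ are $\pm1$. So no $c_r$ fixes $x$, and $x_1x_2x_3\neq0$ at $x$. Both $z$ and $w$ are fixed by $c_1$ and negated by $hc_2$. By \eqref{eq:conj} and \eqref{eq:Gaction}, we can write $z(x)=z_0\sqrt{-1}$ and $w(x)=w_0\sqrt{-1}$ with $z_0,w_0\in\Q$ and $z_0\neq0,\pm1$. Then
\[
w_0^2=\kappa(z_0^4-z_0^2+1).
\]
This forces $\kappa>0$, so $\kappa$ is a square, and so is $z_0^4-z_0^2+1$. It is classical that this happens for rational $z_0$ only when $z_0\in\{0,\pm1\}$ \cite[Chapter 4]{Mordell}, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:maximal}}
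Propositions~\ref{prop:66} and~\ref{prop:sixteen} remove the groups in parts (3) and (4) of Theorem~\ref{thm:main}. If $N\simeq(\Z/2\Z)^3$, then $D$ is even by Lemma~\ref{lem:222}, has no prime factor $\equiv1\pmod4$ by Proposition~\ref{prop:reciprocity}, and differs from $6$ by Proposition~\ref{prop:six}. The finiteness statement is Proposition~\ref{prop:finite}. \qed

\end{document}
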